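# Finiteness for surface counting on Calabi–Yau fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix the rank, $c_1$ and $\mathrm{ch}_2$ of sheaves on a projective Calabi–Yau fourfold, with rank and degree coprime and with orientations chosen. We prove that the DT4 classes for all values of $\mathrm{ch}_3$ and $\mathrm{ch}_4$ are determined by finitely many basic classes and by the invariants of sheaves of dimension at most two. The relation is an explicit product formula. In rank one it is a structure theorem for Hilbert schemes of surfaces. If the surface class has no effective summand of square at most $2$, all but finitely many of its $\mathrm{PT}_1$ invariants vanish, and we give a sharp bound on the range where they can be nonzero. The proof extends CY4 wall-crossing to complexes that are not pairs, using framing functors built from homogeneous bundles on $\mathbb P^4$.

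## 1. Introduction

Changing a stability condition can reveal structure that is hidden in the original moduli problem. The model is curve counting on Calabi–Yau threefolds. Bridgeland [Br] and Toda [T1] showed that the infinitely many stable pair invariants in a given curve class are governed by finitely many numbers and by counts of one-dimensional sheaves.

On a Calabi–Yau fourfold, virtual classes were constructed in [BJ, OT], and their wall-crossing was conjectured in [GJT]. Bojko [B] proved the conjecture for quivers and local fourfolds. Bojko–Kuhn–Liu–Thimm [BKLT] proved it for categories with framing functors and for stable pairs. For curves, the correspondence with Gromov–Witten theory is the subject of [KT].

The new objects in dimension four are surfaces. Bae–Kool–Park [BKP1, BKP2] count them by Hilbert schemes and by $\mathrm{PT}_0$ and $\mathrm{PT}_1$ pairs; see also [GJL]. For a fixed surface class $\gamma$, these spaces depend on two further unbounded parameters, $\beta=\mathrm{ch}_3$ and $n=\chi$. To our knowledge, no general finiteness statement in $(\beta,n)$ was known. There are two obstacles.

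**Problem (I)** Continue wall-crossing beyond $\mathrm{PT}_1$ pairs. The stable objects are then no longer pairs, and the framing functors of [B, §6.4] and [BKLT] are unavailable.

**Problem (II)** Show that what remains is finite.

We solve both problems in every rank coprime to the degree.

### 1.1 Finitely many basic classes

Let $X$ be a projective Calabi–Yau fourfold as in §2, with a very ample class $H$. Fix $r\ge1$ and $c\in H^2(X,\mathbb Z)$ with $\gcd(r,c\cdot H^3)=1$. For a class $\alpha$ of rank $r$ with $c_1=c$, let $M(\alpha)$ be the Gieseker moduli space. For $r=1$ and $c=0$ it is a Hilbert scheme of subschemes of dimension at most two.

Virtual classes are viewed in Joyce's Lie algebra. For a reduced Hilbert polynomial $p$ of degree at most two, let $\mathsf z_p$ be the sum of the invariants counting semistable sheaves with polynomial $p$. Polynomials of smaller degree count as larger, and those of equal degree are ordered lexicographically.

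**Theorem 1.1.** *There are proper moduli spaces $L(\alpha)$ of two-term complexes with the following properties.*

i) *With factors in decreasing order from left to right,*
$$\sum_\alpha[M(\alpha)]^{\rm vir}=\prod_{p>t^2/2}\exp(\operatorname{ad}\mathsf z_p)\ \sum_\alpha[L(\alpha)]^{\rm vir}.$$
*The component of class $\alpha$ is a finite sum. It involves only those $L(\alpha')$ with $\mathrm{ch}_2(\alpha')H^2\ge\mathrm{ch}_2(\alpha)H^2$.*

ii) *For each $A$, only finitely many $\alpha$ with $\mathrm{ch}_2(\alpha)H^2\ge-A$ have $[L(\alpha)]^{\rm vir}\ne0$.*

We call the nonzero $[L(\alpha)]^{\rm vir}$ *basic classes*. The factors with $\deg p=0$ and $\deg p=1$ lead from Hilbert schemes to $\mathrm{PT}_0$ and $\mathrm{PT}_1$ pairs. They are among the applications anticipated in [B, BKLT]. The main points here are the factors with $\deg p=2$ and statement ii).

### 1.2 Vanishing of stable pair invariants

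A $\mathrm{PT}_1$ pair is a pure two-dimensional sheaf $F$ with a section whose cokernel has dimension at most one. Let $P(\gamma,\beta,n)$ be the moduli space of such pairs with $\mathrm{ch}_2(F)=\gamma$, $\mathrm{ch}_3(F)=\beta$ and $\chi(F)=n$. Consider the condition

$(\dagger)$ every nonzero effective class $\gamma'$ such that $\gamma-\gamma'$ is effective or zero satisfies $\gamma'^2>2$.

It holds for every $\gamma$ on a very general complete intersection in projective space.

**Theorem 1.2.** *Suppose that $\gamma$ satisfies $(\dagger)$, and put $d=\gamma\cdot H^2$. Then $[P(\gamma,\beta,n)]^{\rm vir}$ vanishes in the homology of the moduli stack for all but finitely many $(\beta,n)$. It vanishes whenever*
$$|\beta\cdot H|>\tfrac12\,d(d-4).$$
*Both ends of this range are attained on the sextic fourfold.*

In particular, every generating series of tautological $\mathrm{PT}_1$ invariants in class $\gamma$ is a finite sum. By virtual Riemann–Roch [OT], this includes the $K$-theoretic series of [BKP2]. The moduli spaces themselves are nonempty for infinitely many $\beta$ once $\gamma$ is effective. The result resembles the finiteness of Seiberg–Witten basic classes on a surface with $p_g>0$.

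### 1.3 Wall-crossing beyond pairs

We work with extensions of a stable sheaf $G$ and shifts $F[-1]$ of sheaves of dimension at most two. The usual framing $H^0(-(m))$ puts these two kinds of objects in different degrees. We construct a vector bundle $K$ such that $K\otimes G$ has only $H^1$ and $K\otimes F$ has only $H^0$. Then $H^1(K\otimes-)$ is exact on the objects that meet a wall, which answers Problem (I). The idea of prescribing cohomology in this way comes from the supernatural bundles of Eisenbud–Schreyer [ES].

Problem (II) is answered by a two-sided estimate for $\mathrm{ch}_3$. The lower bound comes from the object itself and the upper bound from its dual.

The categories follow Toda [T2] and Beentjes–Calabrese–Rennemo [BCR]. For curves on fourfolds, the analogous chambers appear in [CT]. The flag argument in §7 is due to Mochizuki [M], in the form used in [NY, J2]. Karpov–Moreira have announced a different approach to CY4 wall-crossing; see [BKLT, §1.4].

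### 1.4 Future work

Our results concern the ordinary virtual classes and assume orientability. We do not treat the reduced classes of [BKP1]. We also do not prove a functional equation under $\beta\mapsto-\beta$, which would require crossing one more wall in a second tilt.

## 2. Some notation

- $X$ is a smooth projective complex fourfold with $K_X\cong\mathcal O_X$ and $H^i(\mathcal O_X)=0$ for $i=1,2,3$. We assume that $\int_X\bar a\cup\mathrm{Sq}^2\bar a=0$ for the mod 2 reduction $\bar a$ of every $a\in H^3(X,\mathbb Z)$. By [JU], the stack of perfect complexes is then orientable. We fix an orientation.
- Classes of objects lie in $K^0_{\rm top}(X)$. Put $\mathrm{vd}(\alpha)=1-\chi(\alpha,\alpha)/2$, and call $\alpha$ *even* if this is an integer.
- $\mathcal C$ is the category of sheaves of dimension at most two. For $F\in\mathcal C$, let $F_{\le1}$ be its largest subsheaf of dimension at most one, and let $F^D=\mathcal Ext^2(F,\mathcal O_X)$. The ordinary dual of a sheaf $R$ is $R^*$.
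- For a complex $E$, write $-\chi(E(t))=\cdots+a_2(E)t^2/2+a_1(E)t+a_0(E)$. For $F\in\mathcal C$, we abbreviate $a_i(F[-1])$ to $a_i(F)$. These are the coefficients of the Hilbert polynomial of $F$.
- The slope of a pure two-dimensional sheaf is $a_1/a_2$. Duality $F\mapsto F^D$ negates its Harder–Narasimhan (HN) slopes.

We use three standard facts; see [HL, §§1.7, 3.3].

**(B1)** Pure sheaves with fixed Hilbert polynomial and HN slopes bounded above form a bounded family.

**(B2)** Fix a line bundle $D$. On pure two-dimensional sheaves with bounded $a_2$ and bounded HN slopes, $\chi(F\otimes D)$ is bounded above. This is the Le Potier–Simpson estimate, applied to $h^0(F\otimes D)$ and to $h^2(F\otimes D)=h^0(F^D\otimes D^{-1})$.

**(B3)** Let $Q\in\mathcal C$ range over quotients of members of a bounded family. If $a_2(Q)$ is bounded above, then $a_1(Q)$ is bounded below. If both are bounded above, then $a_0(Q)$ is bounded below. For a two-dimensional subscheme $\Sigma$ of degree $d$,
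$$a_1(\mathcal O_\Sigma)\ge-\tfrac12d(d-4).\tag{2.1}$$
Inequality (2.1) is the bound $g\le(d-1)(d-2)/2$ for a general hyperplane section. The other claims follow from Gotzmann's description of Hilbert polynomials by filtering $Q$ with factors $\mathcal O_Z(-m)$.

## 3. Counting objects in CY4 categories

### 3.1 The Lie algebra

Let $\mathfrak M$ be the stack of objects in the heart $\mathcal B$ of §4.1, and let $\mathfrak M_\alpha^{\rm rig}$ be the rigidification of its part of class $\alpha$. Joyce [J1] defines a Lie bracket on
$$\bigoplus_{\alpha\ne0\text{ even}}H_{2\mathrm{vd}(\alpha)}(\mathfrak M^{\rm rig}_\alpha,\mathbb Q).$$
We use the conventions of [B, §4]. For a cohomology class $\eta$,
$$\langle\eta,[u,v]\rangle=\operatorname{Res}_{z=0}\int_{u\boxtimes v}\frac{\varepsilon\,\Phi^*\eta}{e\big(\mathsf t\otimes R\mathrm{Hom}(E_2,E_1)[1]\big)}.\tag{3.1}$$
Here $u$ and $v$ are lifted to $\mathfrak M$, and $\mathsf t$ is the weight one character of $\mathbb G_m$, with $c_1(\mathsf t)=z$. The map $\Phi$ sends $(E_1,E_2)$ to $\mathsf tE_1\oplus E_2$. The sign $\varepsilon$ compares the orientations under direct sum.

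### 3.2 Virtual classes on smooth covers

We use the following result of [BKLT, §2.2]. It rests on [OT, P] and on [B, Theorem 3.5 and Appendix A].

**Proposition 3.1.** *Let $Y$ be a separated algebraic space of finite type with the resolution property, and let $f:Y\to\mathfrak M^{\rm rig}_\alpha$ be smooth. There is a class $[Y]^{\rm vir}$ of dimension $\mathrm{vd}(\alpha)+\dim f$. It is the Oh–Thomas class when $f$ is an open immersion, and it is compatible with smooth pullbacks and products.*

*Suppose that $f$ factors through a quotient $[Y/\mathbb G_m]$ with the resolution property. Then $[Y]^{\rm vir}$ is equivariant and satisfies virtual localization. A fixed component $Y_0$ on which the objects have weight zero contributes $[Y_0]^{\rm vir}/e(T_f^{\rm mov})$. A component on which they are $\mathsf tE_1\oplus E_2$ is smooth over the product of the two rigidified stacks, and contributes*
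$$\frac{\varepsilon\,[Y_0]^{\rm vir}}{e(T_f^{\rm mov})\;e\big(\mathsf t\otimes R\mathrm{Hom}(E_2,E_1)[1]\big)}.$$

The construction passes to an affine bundle over $Y$ with affine total space. There the obstruction to adding $T_f$ and its shifted dual to the obstruction theory vanishes, and one applies the Oh–Thomas formula.

We set $[Y]^{\rm vir}=0$ when $\alpha$ is odd. This is consistent with products. If both factors are odd, the automorphism $(-1,1)$ of the sum of their orthogonal bundles preserves the cone and reverses the orientation. The class of the product therefore vanishes over $\mathbb Q$.

### 3.3 Invariants counting semistable sheaves

Let $\delta$ be the class of $F[-1]$ for a Gieseker semistable $F\in\mathcal C$. Choose a vector bundle $K$ such that $K\otimes F$ is globally generated and has no higher cohomology. We require this for all such $F$ and for their subquotients with the same reduced Hilbert polynomial. Put $N_\delta=h^0(K\otimes F)$.

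Let $J_\delta$ be the Joyce–Song space. It parametrizes a semistable $F$ and a line in $H^0(K\otimes F)$ that does not come from any proper subsheaf with the same reduced Hilbert polynomial. It is proper, and the forgetful map $\pi:J_\delta\to\mathfrak M^{\rm rig}_\delta$ is smooth. Set
$$\Omega_\delta=\pi_*\big([J_\delta]^{\rm vir}\cap e(T_\pi)\big).$$
Following [J2] and [B, §5.3], define $\mathsf z_\delta$ recursively by
$$\Omega_\delta=\sum_{\delta_1+\dots+\delta_k=\delta}\frac{N_{\delta_1}}{k!}\,[\mathsf z_{\delta_k},[\dots[\mathsf z_{\delta_2},\mathsf z_{\delta_1}]\dots]].\tag{3.2}$$
The $\delta_i$ are classes of semistable sheaves with the same reduced Hilbert polynomial $p$. Let $\mathsf z_p$ be the sum of all $\mathsf z_\delta$ with this polynomial.

By [BKLT, §1.2.1], the $\mathsf z_\delta$ do not depend on $K$. We need this only to state the product formula without mentioning $K$. For degree reasons,
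$$\mathsf z_\delta=0\quad\text{if }\ \mathrm{ch}_2(F)^2=\chi(F,F)>2.\tag{3.3}$$

## 4. The formulation of wall-crossing

### 4.1 The abelian category

Put $\mu=c\cdot H^3/r$. Let $\mathcal B$ consist of the complexes $E$ with cohomology in degrees $0$ and $1$ such that

- $\mathcal H^0(E)$ is torsion-free with all HN slopes at most $\mu$;
- $\mathcal H^1(E)$ has all HN slopes greater than $\mu$, where torsion sheaves have slope $+\infty$.

This heart is noetherian by [BMT, Lemma 3.2.4], whose proof works in any dimension. Its objects form an open substack of the stack of complexes [AB, Appendix A].

The additive function $\mu\cdot\mathrm{rk}-c_1\cdot H^3$ is nonnegative on $\mathcal B$. Its kernel $\mathcal A$ is therefore closed under subobjects, quotients and extensions. The rank zero objects of $\mathcal A$ form $\mathcal C[-1]$.

Call $E\in\mathcal A$ *heavy* if it has rank $r$ and $c_1=c$. Equivalently, $\mathcal H^0(E)$ is slope stable with these invariants and $\mathcal H^1(E)\in\mathcal C$. By coprimality, for every subobject $E'$ of a heavy $E$, either $E'$ or $E/E'$ lies in $\mathcal C[-1]$.

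Write $S(E)[-1]$ for the largest subobject of $E$ in $\mathcal C[-1]$, and put $T(E)=\mathcal H^1(E)$. The largest quotient of $E$ in $\mathcal C[-1]$ is $T(E)[-1]$.

### 4.2 Stability

Let $\Pi$ be the ordered set of polynomials $1$, $t+s$ and $t^2/2+st+u$, with $s,u\in\mathbb Q$. Every sheaf in $\mathcal C$ has an HN filtration indexed by $\Pi$.

Let $p_S(E)$ be the largest HN polynomial of $S(E)$, or $-\infty$ if $S(E)=0$. Let $p_T(E)$ be the smallest HN polynomial of $T(E)$, or $+\infty$ if $T(E)=0$. A heavy object is *$p$-semistable* if
$$p_S(E)\le p\le p_T(E).$$
Let $\mathfrak W_p(\alpha)$ be the stack of these objects in class $\alpha$. An object $F[-1]$ is *light* if $F$ is semistable with reduced Hilbert polynomial $p$.

This is stability for an additive function. For the three types of $p$, respectively, set
$$\theta_p=(-a_2,\,-a_1),\qquad(-a_2,\ a_0-sa_1),\qquad(a_1-sa_2,\ a_0-ua_2),$$
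with values in the lexicographically ordered group $\mathbb Q^2$. Subtract a multiple of the rank so that $\theta_p(\alpha)=0$. Then $E$ is $p$-semistable exactly when $\theta_p(E')\le0$ for all subobjects $E'$. The subobjects with $\theta_p(E')=0$ are those for which $E'$ or $E/E'$ is light or zero. From now on, *subobjects and quotients at the wall* mean these.

For an upper set $U\subset\Pi$, let $M^U(\alpha)$ be the rigidified stack of heavy objects such that $p_S(E)\notin U$ and $p_T(E)\in U\cup\{+\infty\}$. Write $M^{p+}$ for $U=\{q>p\}$ and $M^{p-}$ for $U=\{q\ge p\}$. Inside $\mathfrak W_p$, the objects of $M^{p+}$ are those with no light quotient. The objects of $M^{p-}$ are those with no light subobject. We have $M^\emptyset=M$, and we define
$$L(\alpha)=M^{p_0+}(\alpha),\qquad p_0=t^2/2.$$

Call $p$ a *wall* for $\alpha$ if some object of $\mathfrak W_p(\alpha)$ has a nonzero light subobject or quotient. If $M^U(\alpha)\ne M^{U'}(\alpha)$ with $U\subset U'$, choose an object $E$ lying in only one of them. Then $p_S(E)$ or $p_T(E)$ is a wall in $U'\setminus U$. So $M^U(\alpha)$ depends only on the walls contained in $U$.

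### 4.3 Assumptions and the wall-crossing theorem

**Assumption 4.1.** For all $p$ and $\alpha$:

a) $\mathfrak W_p(\alpha)$ is open in $\mathfrak M$, is of finite type, and has a separated good moduli space $W_p(\alpha)$.

b) There is a vector bundle $K$ with the following property. For every nonzero subquotient $E$ at the wall of an object of $\mathfrak W_p(\alpha)$, the cohomology of $K\otimes E$ is nonzero and concentrated in degree $1$. If $E=F[-1]$ is light, then $K\otimes F$ is globally generated. We write $\mathrm{Fr}(E)=H^1(K\otimes E)$.

c) $\mathfrak W_p(\alpha)$ has the resolution property.

d) $W_p(\alpha)$ is proper.

**Theorem 4.2.** *Under Assumption 4.1, the $M^{p\pm}(\alpha)$ are proper algebraic spaces, and*
$$\sum_\alpha[M^{p+}(\alpha)]^{\rm vir}=\exp(\operatorname{ad}\mathsf z_p)\sum_\alpha[M^{p-}(\alpha)]^{\rm vir}.$$

We check the assumption in §5, deduce the main theorems in §6, and prove Theorem 4.2 in §7.

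## 5. Checking assumptions

### 5.1 Boundedness and finiteness of walls

For a heavy object $E$, put $R=\mathcal H^0(E)^{**}$, $Q=R/\mathcal H^0(E)$, $S=S(E)$ and $T=T(E)$. Let $B_R=\mathcal Ext^1(R^*,\mathcal O_X)$. It has dimension at most one because $R^*$ is reflexive.

**Lemma 5.1.** *The object $E$ has a filtration with factors $S[-1]$, $R$ and $T'[-1]$, and there is an exact sequence*
$$0\to Q\to S\to T\to T'\to0.$$
*The sheaf $T'_{\le1}$ embeds in $B_R$. There is a map $R^*\to T'^D$ whose cokernel has dimension at most one.*

*Proof.* The quotient $E/S[-1]$ has no nonzero subobject in $\mathcal C[-1]$. Its $\mathcal H^0$ is therefore reflexive, and so equals $R$. Let $T'$ be its $\mathcal H^1$. This gives the filtration and the exact sequence. The extension class $\xi\in\mathrm{Ext}^2(T',R)$ restricts nontrivially to every nonzero subsheaf of $T'$.

The complex $R\mathcal Hom(R^*,\mathcal O_X)$ has $\mathcal H^0=R$ and $\mathcal H^1=B_R$. Truncating it gives an exact sequence, natural in $F\in\mathcal C$,
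$$\mathrm{Hom}(F,B_R)\to\mathrm{Ext}^2(F,R)\to\mathrm{Hom}(R^*,F^D).$$
Suppose that $F\subset T'$ and that $\xi|_F$ maps to zero on the right. Then $\xi|_F$ comes from a map $F\to B_R$. This map is injective, since $\xi$ vanishes on its kernel. The argument applies to $F=T'_{\le1}$, for which $F^D=0$.

Now consider the map $R^*\to T'^D$ induced by $\xi$. Suppose that its cokernel has dimension two. Duality at a generic point of the cokernel gives a two-dimensional $F\subset T'$ such that $R^*\to F^D$ vanishes generically. It then vanishes everywhere, since $F^D$ is pure. But such an $F$ cannot embed in $B_R$. ∎

Fix $A$. Below, $C$ denotes constants that depend only on $X,H,r,c$ and $A$.

**Lemma 5.2.** *Let $E$ be $p$-semistable with $a_2(E)\le A$. Then $a_2(E)\ge-C$, and the following hold.*

i) *If $p=t^2/2+st+u$, then*
$$-C+s\,a_2(T)\le a_1(E)\le C+s\,a_2(S).\tag{5.1}$$
*If also $|s|\le A$, then $-\chi(E\otimes D)$ is bounded above for each fixed line bundle $D$. Those $E$ with $|s|\le A$ and $a_0(E)\ge-A$ form a bounded family.*

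ii) *If $\deg p\le1$, then $a_1(E)\ge-C$. If $p=t+s$ and $a_1(E)\le A$, then*
$$-C+s\,a_1(T)\le a_0(E)\le C+s\,a_1(S_{\le1}).\tag{5.2}$$
*Those $E$ that also have $|s|\le A$ and $a_0(E)\ge-A$ form a bounded family.*

iii) *If $p=1$, then those $E$ with $a_1(E),a_0(E)\le A$ form a bounded family.*

*Proof.* We use the two decompositions
$$a_i(E)=a_i(R)+a_i(Q)+a_i(T)=a_i(R)+a_i(S)+a_i(T').$$
Bogomolov's inequality gives $a_2(R)\ge-C$. Hence $a_2(E)\geq -C$, and $a_2$ is bounded on $Q,T,S$ and $T'$. Also $a_2(R)\le A$, so the stable reflexive sheaves $R$ form a bounded family [La, Theorem 4.4]. So do the sheaves $R^*$ and $B_R$.

By (B3), $a_1(Q)\ge-C$. By Lemma 5.1 and (B3), the HN slopes of $T'^D$ are bounded below. Those of $T'/T'_{\le1}$ are therefore bounded above. Since $T'_{\le1}\subset B_R$, we get $a_1(T')\le C$.

i) Here $S$ is pure with slopes at most $s$, and $a_1(T)\ge s\,a_2(T)$. The two decompositions give (5.1).

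Assume that $|s|\le A$. Then $a_1(S)=a_1(E)-a_1(R)-a_1(T')\ge-C$, so all slopes of $S$ are bounded. The sheaf $T'/T'_{\le1}$ is a quotient of $T$, so its slopes are at least $s$ and hence bounded. By (B2), the Euler characteristics of the twists by $D$ of
$$S,\qquad T'/T'_{\le1},\qquad T'_{\le1}$$
are bounded above. For the last sheaf, use $h^0(B_R\otimes D)$ instead. This bounds $-\chi(E\otimes D)$ above.

If $a_0(E)\ge-A$, each of the three sheaves has only finitely many possible Hilbert polynomials. The first two are then bounded by (B1), and the third is bounded as a subsheaf of $B_R$. Thus $E$ is an iterated extension of objects from bounded families.

ii) Now $\dim T\le1$, so the first decomposition gives $a_1(E)\ge-C$. Let $p=t+s$ and $a_1(E)\le A$. Then $a_1(Q)\le C$, so $a_0(Q)\ge-C$ by (B3). Together with $a_0(T)\ge s\,a_1(T)$, this gives the lower bound in (5.2).

The sheaf $S/S_{\le1}$ is generically a quotient of $R$, so its slopes are bounded below. The second decomposition then bounds $a_1$ on $S/S_{\le1}$ and on $S_{\le1}$. Hence $a_0(S/S_{\le1})\le C$ by (B2). We also have $T'\subset B_R$, and $S_{\le1}$ is pure with slopes at most $s$. The upper bound follows, and boundedness follows as in i).

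iii) Here $T$ has dimension zero. By (B3), the quotient $Q$ of $R$ has finitely many possible Hilbert polynomials, and $T$ has bounded length. ∎

**Proposition 5.3.** *Each $\alpha$ has finitely many walls. For each $p$, there are finitely many decompositions $\alpha=\alpha'+\delta$ with $\mathfrak W_p(\alpha')\ne\emptyset$ and $\delta$ the class of a light object.*

*Proof.* At a wall there is a semistable object $E=E'\oplus F[-1]$ of class $\alpha$, with $F[-1]\ne0$ light. The sheaf $F$ is a summand of both $S(E)$ and $T(E)$, and its multiplicity is bounded in terms of $\alpha$. By (B1), this proves the second claim.

If $\deg p=2$, then $a_2(S)$ and $a_2(T)$ are both at least $1$. The left side of (5.1) bounds $s$ above, and the right side bounds it below. Lemma 5.2.i) bounds $a_0(E')$ above, and (B2) bounds $a_0(F)$ above. Their sum is fixed, so $F$ has finitely many possible Hilbert polynomials.

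If $\deg p=1$, the same argument with (5.2) bounds $s$. There is only one polynomial of degree zero. ∎

### 5.2 Openness and good moduli spaces

Consider a family of heavy objects over a scheme of finite type. After stratifying the base, choose $V=\mathcal O_X(-m)^{\oplus k}$ and a map $V[-1]\to E$ that is surjective on $\mathcal H^1$. Its cone $G$ is a torsion-free sheaf. For $F\in\mathcal C$ we have
$$\mathrm{Hom}(F[-1],E)=\mathrm{Ext}^1(F,G)=\mathrm{Hom}(F,G^{**}/G).$$
Hence $S(E)=G^{**}/G$. On a finer stratification, $S(E)$, $T(E)$ and their HN filtrations form flat families. So $p_S$ and $p_T$ are constructible functions.

Suppose that the generic member of a family over a discrete valuation ring admits a nonzero map from $F[-1]$, with $F$ semistable. Langton's theorem extends $F$ to a semistable family, and semicontinuity gives a nonzero map on the special fibre. The same holds for maps to $F[-1]$. Thus $\mathfrak W_p(\alpha)$ and $M^U(\alpha)$ are stable under generization, and therefore open. By Lemma 5.2, $\mathfrak W_p(\alpha)$ is of finite type.

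We now apply a theorem of Alper–Halpern-Leistner–Heinloth [AHH, §7]. Consider a noetherian heart whose objects form an open substack, and an additive function with values in a totally ordered abelian group. If the semistable locus of a class is open and quasi-compact, it has a separated good moduli space. Applied to $\mathcal B$ and $\theta_p$, this proves Assumption 4.1.a).

### 5.3 Framing bundles

**Proposition 5.4.** *Let $\mathcal G$ be a bounded family of nonzero torsion-free sheaves, and let $\mathcal F$ be a bounded family in $\mathcal C$. There is a vector bundle $K$ such that:*

- *for $G\in\mathcal G$, the cohomology of $K\otimes G$ is nonzero and concentrated in degree $1$;*
- *for $F\in\mathcal F$, the sheaf $K\otimes F$ is globally generated and has no higher cohomology.*

*Proof.* We first choose a finite map $f:X\to\mathbb P^4$ such that $f(\operatorname{Supp}F)$ contains no line for any $F\in\mathcal F$. Let the supports be parametrized by a scheme of dimension $e$.

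Fix one support $\Sigma$. Suppose that three sections of $\mathcal O_X(lH)$ vanish on a curve in $\Sigma$. Then one of them vanishes on a positive-dimensional component of the locus cut out on $\Sigma$ by the preceding ones. Such triples therefore have codimension at least $l+1$. Lines in $\mathbb P^4$ form a six-dimensional family. For $l+1>e+6$, five general sections thus define a suitable $f$.

Let $\mathrm{Gr}$ be the Grassmannian of lines, with incidence correspondence
$$\mathbb P^4\xleftarrow{\ a\ }\mathcal I\xrightarrow{\ b\ }\mathrm{Gr}.$$
The map $a$ is a $\mathbb P^3$-bundle and $b$ is a $\mathbb P^1$-bundle. For $k,m>0$, put
$$K=f^*\big(a_*b^*\mathcal O(m)\otimes\mathcal O_{\mathbb P^4}(-k)\big).$$
For any sheaf $E$ on $X$, the projection formula gives
$$R\Gamma(K\otimes E)=R\Gamma\big(\mathrm{Gr},\ Rb_*a^*(f_*E(-k))\otimes\mathcal O(m)\big).$$

Choose $k$ so that every $f_*G$ embeds in a sum of copies of $\mathcal O(k-2)$. Then $b_*a^*(f_*G(-k))=0$, while $R^1b_*$ has positive rank. For $F\in\mathcal F$, the map $b$ is finite on the support of $a^*f_*F$, so only $b_*$ is nonzero.

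Serre vanishing now gives the claims about cohomology for $m\gg0$. It does so uniformly, because the families are bounded. Applying the argument also to $F(-H)$ and $F(-2H)$ makes $K\otimes F$ regular, and hence globally generated. ∎

By Lemma 5.2 and Proposition 5.3, the subquotients at the wall of objects in $\mathfrak W_p(\alpha)$ form a bounded family. Apply Proposition 5.4 to their sheaves $\mathcal H^0$ and $\mathcal H^1$. This proves Assumption 4.1.b).

### 5.4 The resolution property

With this choice of $K$, the map $\mathrm{Fr}(E)\to H^0(K\otimes T(E))$ is surjective. Hence the evaluation map
$$K^*\otimes\mathrm{Fr}(E)[-1]\to E$$
is surjective on $\mathcal H^1$. Its cone is a sheaf $G$, flat in families, and $E\cong[G\to K^*\otimes\mathrm{Fr}(E)]$.

Let $\mathfrak T$ be the stack of triples $(G,V,G\to K^*\otimes V)$, where $V$ is a vector space. It is affine over the product of the stack of sheaves and $B\mathrm{GL}$. Its open substacks of finite type therefore have the resolution property.

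The construction above gives maps
$$\mathfrak W_p(\alpha)\xrightarrow{\ i\ }\mathfrak T^\circ\xrightarrow{\ \rho\ }\mathfrak W_p(\alpha),\qquad\rho\circ i\cong\mathrm{id},$$
for one such open substack $\mathfrak T^\circ$. Given a coherent sheaf on $\mathfrak W_p(\alpha)$, write its pullback by $\rho$ as a quotient of a vector bundle, and then pull back by $i$. This proves Assumption 4.1.c).

Taking weight zero summands passes the property to the rigidification. It also passes to the projective bundles, flag bundles and $\mathbb G_m$-quotients used in §7.

### 5.5 Properness

Lemma 7.1 below uses only Assumption 4.1.a) and b). It shows that $M^{p\pm}(\alpha)$ are proper whenever $W_p(\alpha)$ is.

Every $E\in\mathfrak W_p(\alpha)$ has a largest light quotient $F[-1]$, whose kernel $E'$ lies in $M^{p+}$. The objects $E$ and $E'\oplus F[-1]$ have the same image in $W_p(\alpha)$. So the separated space $W_p(\alpha)$ is covered by the images of $M^{p+}(\alpha)$ and of finitely many products of a space $M^{p+}(\alpha')$ with a Gieseker moduli space. It is proper as soon as these spaces $M^{p+}$ are.

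Start with the projective space $M^\emptyset(\alpha)$, and cross the finitely many walls of $\alpha$ in decreasing order.

- At $p=1$, all the spaces $M^{p+}(\alpha')$ are Gieseker moduli spaces.
- At walls of degree one, $\alpha'$ has the same $a_2$ as $\alpha$ and smaller $a_1$. We use induction on $a_1$, which is bounded below by Lemma 5.2.ii).
- At walls of degree two, $\alpha'$ has smaller $a_2$. We use induction on $a_2$, which is also bounded below.

This proves Assumption 4.1.d). It also shows that every $M^U(\alpha)$ is a proper algebraic space.

## 6. Applications

### 6.1 The product formula

**Corollary 6.1.** *For upper sets $U\subset U'$ in $\Pi$,*
$$\sum_\alpha[M^U(\alpha)]^{\rm vir}=\prod_{p\in U'\setminus U}\exp(\operatorname{ad}\mathsf z_p)\ \sum_\alpha[M^{U'}(\alpha)]^{\rm vir}.$$
*The factors are in decreasing order, and each component is a finite sum.*

*Proof.* Apply Theorem 4.2 at the walls of $\alpha$ in $U'\setminus U$, and then repeat for each new heavy class that appears. A polynomial that is not a wall for a class contributes nothing to it.

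There are finitely many terms at each step by Proposition 5.3. The process stops for the reasons given in §5.5. The wall of degree zero is crossed once. Steps of degree one lower $a_1$, and steps of degree two lower $a_2$. ∎

Taking $U=\emptyset$ and $U'=\{p>p_0\}$ proves Theorem 1.1.i).

### 6.2 Finiteness

*Proof of Theorem 1.1.ii).* Suppose that $[L(\alpha)]^{\rm vir}\ne0$. Then $L(\alpha)$ is nonempty and $\chi(\alpha,\alpha)\le2$. Choose $E\in L(\alpha)$. It is $p_0$-semistable, and $a_2(E)$ is bounded above.

The sheaf $R$ lies in a bounded family, and $Q$ and $T$ have bounded degree. So $\mathrm{ch}_2(\alpha)$ takes finitely many values.

For a rational divisor class $D$, put
$$h(D)=-\mathrm{ch}_4(\alpha)-\mathrm{ch}_3(\alpha)\cdot D.$$
For a fixed integral $D$, this differs from $-\chi(E\otimes D)$ by a quantity that depends only on $r,c$ and $\mathrm{ch}_2$. Lemma 5.2.i) therefore gives $h(-2c)\le C$.

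Riemann–Roch shows that $\chi(\alpha,\alpha)+2r\,h(-c/r)$ also depends only on $r,c$ and $\mathrm{ch}_2$. Hence $h(-c/r)\ge-C$. Since $h$ is affine,
$$h(-c/r)=\Big(1-\frac1{2r}\Big)h(0)+\frac1{2r}\,h(-2c).$$
It follows that $h(0)$, and so $a_0(E)$, is bounded below. By Lemma 5.2.i), the objects $E$ form a bounded family. They therefore have finitely many classes. ∎

### 6.3 Stable pairs

Let $r=1$ and $c=0$. Then $R=\mathcal O_X$ and $B_R=0$. Write $\alpha=[\mathcal O_X]-[F]$, where $F$ has invariants $(\gamma,\beta,n)$. Note that $a_1(F)=\beta\cdot H$.

Take $U=\{\deg p\le1\}$. For $E\in M^U(\alpha)$, Lemma 5.1 gives $T'=0$. So $E=[\mathcal O_X\to S]$, with $S$ pure of dimension two and cokernel of dimension at most one. Conversely, every such pair lies in $M^U$. By [BKP1], pairs embed as an open subspace of the space of complexes with fixed determinant. Thus $P(\gamma,\beta,n)$, with its virtual class, is the union of the $M^U(\alpha)$ over the finitely many $\alpha$ with these invariants.

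*Proof of Theorem 1.2.* Every two-dimensional sheaf occurring in Corollary 6.1 for $\alpha$ has a class $\gamma'$ such that $\gamma-\gamma'$ is effective or zero. By $(\dagger)$ and (3.3), its invariant vanishes. Therefore
$$[M^U(\alpha)]^{\rm vir}=[L(\alpha)]^{\rm vir}=[M^\Pi(\alpha)]^{\rm vir}.\tag{6.1}$$
The first equality and Theorem 1.1.ii) give finiteness.

If $M^U(\alpha)$ is nonempty, the image of the section is $\mathcal O_\Sigma$ for a subscheme $\Sigma$ of degree $d$. Then (2.1) gives $\beta\cdot H\ge-d(d-4)/2$.

If $E\in M^\Pi(\alpha)$, then $S=0$. By Lemma 5.1, $T$ is pure and $T^D$ has a section whose cokernel has dimension at most one. Applying (2.1) to the image of this section gives
$$\beta\cdot H=a_1(T)=-a_1(T^D)\le\tfrac12d(d-4).$$
By (6.1), both inequalities are necessary for the virtual class to be nonzero. Sharpness is shown in Example 6.2. ∎

**Example 6.2.** Let $X$ be a very general complete intersection in projective space. Then $H^3(X,\mathbb Z)=0$. By the Lefschetz and Noether–Lefschetz theorems, every integral Hodge class in $H^4(X)$ is an integer multiple of $H^2$. Since $H^4\ge6$, condition $(\dagger)$ always holds.

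Let $X$ be the sextic and $\gamma=H^2$. The bound reads $|\beta\cdot H|\le6$. A pure surface of degree six attains equality in (2.1) only if its general hyperplane section is a plane curve. It is then a linear section $\Sigma=X\cap\mathbb P^3$.

For $\beta\cdot H=-6$ and $n=11$, the space of pairs is therefore $\mathrm{Gr}(2,6)$. It is smooth of the expected dimension $11-3=8$. Its class is nonzero because the Plücker class is tautological.

For $\beta\cdot H=6$ and $n=11$, the space $M^\Pi$ consists of the derived duals of the ideal sheaves $I_\Sigma$. It is again $\mathrm{Gr}(2,6)$, so the $\mathrm{PT}_1$ class is nonzero by (6.1).

**Remark 6.3.** Some hypothesis like $(\dagger)$ is to be expected. On the noncompact fourfold $\mathrm{Tot}(\mathcal O_{\mathbb P^2}(-1)\oplus\mathcal O_{\mathbb P^2}(-2))$, the zero section has $\gamma^2=2$. Infinitely many of its $\mathrm{PT}_1$ invariants are nonzero [BKP2, §1.3].

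## 7. Proving wall-crossing

Fix $p$, $\alpha$ and $K$ as in Assumption 4.1. Write $N_{\alpha'}$ for the dimension of $\mathrm{Fr}$ on a class $\alpha'$, and put $N=N_\alpha$. All subobjects and quotients in this section are taken at the wall.

### 7.1 Flags

A *flagged object* is an $E\in\mathfrak W_p(\alpha)$ with a full flag $V_\bullet$ in $\mathrm{Fr}(E)$. Each subquotient $E'$ inherits a flag. It also inherits a set $I(E')\subset\{1,\dots,N\}$ of indices where the induced filtration jumps.

Choose positive rational numbers $w_j$ with $w_j>N^2w_{j+1}$. We require the averages
$$\kappa_I=\frac1{|I|}\sum_{j\in I}w_j$$
to be distinct for distinct nonempty sets $I$. For $\kappa>0$, call a flagged object *$\kappa$-semistable* if

- $\kappa_{I(F)}\le\kappa$ for each nonzero light subobject $F$;
- $\kappa_{I(F)}\ge\kappa$ for each nonzero light quotient $F$.

Here and below, $F$ denotes the light object itself.

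**Lemma 7.1.** *For rational $\kappa$, the $\kappa$-semistable stack has a good moduli space that is proper over $W_p(\alpha)$. If $\kappa$ differs from every $\kappa_I$, the rigidified stack is an algebraic space. If $W_p(\alpha)$ is proper, then so are $M^{p\pm}(\alpha)$.*

*Proof.* The functor $\mathrm{Fr}$ is exact and kills no nonzero subquotient, so it is faithful on endomorphisms. Its frame bundle is therefore an algebraic space. This space is cohomologically affine over $W_p(\alpha)$, and hence affine over it. So we may use relative GIT for the $\mathrm{GL}_N$-action on its product with the flag variety.

Put $w_{N+1}=0$, and use the relatively ample linearization
$$\bigotimes_j(\det V_j)^{w_{j+1}-w_j}\otimes(\det\mathrm{Fr})^{\kappa}\otimes(\det E|_x)^{\lambda}.$$
Here $x\in X$ is fixed, and $\lambda$ is chosen so that scalars act trivially. The last factor has weight zero on light objects.

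One-parameter subgroups with a limit correspond to filtrations at the wall. The Hilbert–Mumford criterion therefore gives exactly the inequalities above. If $\kappa$ is not an average, all of them are strict. Automorphism groups are connected, so stable objects have only scalar automorphisms.

For $\kappa\gg0$, the quotient is the full flag bundle over $M^{p+}(\alpha)$. For small $\kappa$, it is the full flag bundle over $M^{p-}(\alpha)$. This proves the last claim. ∎

For $0\le\ell\le N$, call a flagged object *$\ell$-stable* if

- $\mathrm{Fr}(F)\cap V_\ell=0$ for every light subobject $F$;
- $V_\ell\to\mathrm{Fr}(F)$ is nonzero for every nonzero light quotient $F$.

This is $\kappa$-stability for $w_{\ell+1}<\kappa<w_\ell/N$, where $w_0=\infty$. Let $B_\alpha(\ell)$ be the resulting proper algebraic space. Let $\pi$ denote the maps forgetting flags, and put
$$m_\alpha(\ell)=\frac1{N!}\,\pi_*\big([B_\alpha(\ell)]^{\rm vir}\cap e(T_\pi)\big).$$
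The flag variety has Euler characteristic $N!$. Hence
$$m_\alpha(0)=[M^{p+}(\alpha)]^{\rm vir},\qquad m_\alpha(N)=[M^{p-}(\alpha)]^{\rm vir}.\tag{7.1}$$

### 7.2 Wall-crossing for flags

Between $(j-1)$-stability and $j$-stability, $\kappa$ crosses exactly the values $\kappa_I$ with $\min I=j$. Fix one such $I$. Let $\mathfrak B$ be the rigidified $\kappa_I$-semistable stack, and let $B^+$ and $B^-$ be the spaces just above and below the wall.

The averages are distinct, and the jump sets of the Jordan–Hölder factors are disjoint. A strictly semistable object therefore has exactly two stable factors: a light $F$ with jump set $I$, and a heavy $E'$. It lies outside $B^+$ exactly when $F$ is a quotient. It lies outside $B^-$ exactly when $F$ is a subobject.

The inequalities $w_i>N^2w_{i+1}$ describe the two factors:

- $F$ is stable exactly when no proper subobject contains the first line of its flag;
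- $E'$ is stable exactly when it is $(j-1)$-stable.

Indeed, a proper subset of $I$ has average greater than $\kappa_I$ exactly when it contains $j$. A set disjoint from $I$ has average greater than $\kappa_I$ exactly when it contains an index smaller than $j$.

The split objects thus form the spaces $\widetilde J_\delta\times B_{\alpha-\delta}(j-1)$ with $N_\delta=|I|$. Here $\widetilde J_\delta\to J_\delta$ is the bundle of full flags extending the given line.

**Proposition 7.2.** *We have*
$$\pi_*\big([B^+]^{\rm vir}\cap e(T_\pi)\big)-\pi_*\big([B^-]^{\rm vir}\cap e(T_\pi)\big)=\sum_{N_\delta=|I|}(N_\delta-1)!\,(N-N_\delta)!\ [\Omega_\delta,\,m_{\alpha-\delta}(j-1)].$$

*Proof.* We may assume that $\alpha$ is even and that strictly semistable objects exist. Since $\mathrm{Fr}(E')\ne0$, we can choose $k\notin I$. The line bundle
$$\Lambda=(V_j/V_{j-1})\otimes(V_k/V_{k-1})^{-1}$$
descends to $\mathfrak B$. At a split object, scaling $F$ acts on it with weight one.

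Write the points of $\mathbb P_{\mathfrak B}(\mathcal O\oplus\Lambda)$ as $(b,[x:y])$. Let $Z$ be the complement of
$$\{y=0,\ b\notin B^+\}\ \cup\ \{x=0,\ b\notin B^-\}.$$
Along a filtration with $F$ as a subobject, $[x:y]$ tends to $[1:0]$ unless $x=0$. Along one with $F$ as a quotient, it tends to $[0:1]$ unless $y=0$. The linearization $\mathcal O(2)\otimes\Lambda$ has opposite weights on the two sections. Its stable and semistable loci therefore both equal $Z$.

Stabilizers on $Z$ are trivial because $\Lambda$ has weight one. So $Z$ is a proper algebraic space, smooth over $\mathfrak M_\alpha^{\rm rig}$. It is a master space in the sense of Thaddeus [Th].

Let $\mathbb G_m$ act on $Z$ by scaling $x$. There are three kinds of fixed loci:

1) $B^+$, at $y=0$, with normal weight $-1$;

2) $B^-$, at $x=0$, with normal weight $+1$;

3) the spaces $\widetilde J_\delta\times B_{\alpha-\delta}(j-1)$, at $xy\ne0$. Here the action is compensated by scaling $F$, so the objects are $\mathsf tF\oplus E'$.

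Let $\eta\in H^*(\mathfrak M_\alpha^{\rm rig})$. Since $Z$ is proper, the equivariant integral of $\eta\cdot e(T_\pi)$ over $[Z]^{\rm vir}$ is a polynomial in $z$. Its residue is therefore zero. We compute this residue by Proposition 3.1.

The first two loci contribute the integrals of $\eta\cdot e(T_\pi)$ over $[B^+]^{\rm vir}$ and $[B^-]^{\rm vir}$, with signs $-$ and $+$ respectively.

On the third locus, the tangent line of the $\mathbb P^1$-bundle has weight zero. The moving part of $e(T_\pi)$ therefore cancels $e(T_f^{\rm mov})$. The fixed part of $T_\pi$ is the sum of the relative tangent bundles of the two flag bundles. What remains is the residue (3.1), evaluated on the classes
$$(N_\delta-1)!\,\Omega_\delta\qquad\text{and}\qquad(N-N_\delta)!\,m_{\alpha-\delta}(j-1).$$
The sum of all contributions is zero, which proves the formula. ∎

### 7.3 Projecting flags to complexes

There are $\binom{N-j}{N_\delta-1}$ subsets $I$ of size $N_\delta$ with minimum $j$. Summing Proposition 7.2 over them gives
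$$m_\alpha(j-1)-m_\alpha(j)=\sum_\delta\frac{(N-j)!\,(N-N_\delta)!}{(N-N_\delta-j+1)!\ N!}\ [\Omega_\delta,\,m_{\alpha-\delta}(j-1)],\tag{7.2}$$
where the sum is over $N_\delta\le N-j+1$.

Introduce the polynomials
$$\mathsf m_\alpha(y)=\sum_{\ell=0}^{N}\binom N\ell(1-y)^\ell\,y^{N-\ell}\,m_\alpha(\ell).$$
By (7.1), $\mathsf m_\alpha(0)=[M^{p-}(\alpha)]^{\rm vir}$ and $\mathsf m_\alpha(1)=[M^{p+}(\alpha)]^{\rm vir}$. Their derivatives are
$$\mathsf m_\alpha'(y)=\sum_{j=1}^N\frac{N!}{(j-1)!\,(N-j)!}\,(1-y)^{j-1}y^{N-j}\big(m_\alpha(j-1)-m_\alpha(j)\big).$$
After substituting (7.2), the factorials combine to $\binom{N-N_\delta}{j-1}$. We obtain
$$\mathsf m_\alpha'(y)=\sum_\delta y^{N_\delta-1}\,[\Omega_\delta,\mathsf m_{\alpha-\delta}(y)].\tag{7.3}$$
The same equation holds for every heavy subquotient class of $\alpha$, with the same bundle $K$.

Put $\mathsf Z(y)=\sum_\delta y^{N_\delta}\mathsf z_\delta$. The defining relation (3.2) says that
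$$\sum_\delta y^{N_\delta-1}\Omega_\delta=\sum_{k\ge1}\frac1{k!}(\operatorname{ad}\mathsf Z)^{k-1}\,\mathsf Z'(y).$$
By the formula for the derivative of an exponential, $\exp(\operatorname{ad}\mathsf Z(y))\sum_{\alpha'}\mathsf m_{\alpha'}(0)$ solves (7.3). A solution is determined by its value at $y=0$, by induction on $N$. Setting $y=1$ proves Theorem 4.2. ∎
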